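\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}^+}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Wild equilibria in isotropic elasticity]{Frame indifference and isotropy do not rule out wild equilibria in 3-D polyconvex elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Nonlinear elasticity, polyconvexity, isotropy, partial regularity, non-uniqueness, convex integration.}
\subjclass[2020]{Primary 74B20; Secondary 35B65, 35J47, 49N60, 74G40}

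\begin{abstract}
Weak solutions of polyconvex Euler--Lagrange systems can be Lipschitz and nowhere $C^1$, but the known examples lack the rotational symmetries of an elastic material. We ask whether these symmetries restore partial regularity, and show that in three dimensions they do not. Our approach treats the stored energy as one of the unknowns.

We find smooth, frame-indifferent, isotropic, polyconvex stored energies, blowing up under total compression, whose equilibrium equations have bi-Lipschitz solutions with affine boundary values that are nowhere $C^1$. The solutions are strict weak local minimizers. The energy can be taken $C^1$-close to any compressible Mooney--Rivlin energy, and equal to it outside a small set of stretches.

Moreover, the failure of partial regularity is typical. Nowhere $C^1$ equilibria exist for a $C^1$-open and dense set of energies in Ball's class of isotropic polyconvex materials.
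\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{system}
\dv DW(Du)=0\qquad\text{in }\Omega\subset\R^3,
\end{equation}
which governs the equilibria of a homogeneous elastic body. Here $u$ is the deformation and $W\colon\GL\to\R$ is the stored energy, where $\GL=\{F\in\R^{3\times3}:\det F>0\}$. The energy of an elastic material is \emph{frame-indifferent}: $W(QF)=W(F)$ for $Q\in SO(3)$. It is \emph{isotropic} if also $W(FQ)=W(F)$. It then depends only on the singular values $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of $F$, the principal stretches.

We work with the isotropic energies introduced by Ball \cite{Ball77}. Put
\[
\nu(\lambda)=(\lambda_1,\ \lambda_2,\ \lambda_3,\ \lambda_2\lambda_3,\ \lambda_3\lambda_1,\ \lambda_1\lambda_2,\ \lambda_1\lambda_2\lambda_3).
\]
Let $\mathcal B$ be the class of energies $W(F)=g(\nu(\lambda))$, where $g\in C^\infty((0,\infty)^7)$ satisfies
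\begin{enumerate}
\item[(B1)] $g$ is symmetric in $(\nu_1,\nu_2,\nu_3)$ and in $(\nu_4,\nu_5,\nu_6)$;
\item[(B2)] $D^2g$ is positive definite and $\partial_ig>0$ for $i=1,\dots,6$.
\end{enumerate}
Every $W\in\mathcal B$ is frame-indifferent and isotropic. It is smooth \cite{Ball84}, and it is \emph{polyconvex}, that is, a convex function of $(F,\cof F,\det F)$ \cite[Theorem 5.2]{Ball77}. The class contains the compressible Mooney--Rivlin energies
\begin{equation}\label{MR}
W_0(F)=a|F|^2+b|\cof F|^2+\Gamma(\det F),\qquad a,b>0,\quad \Gamma''>0,
\end{equation}
and the Ogden energies with exponents greater than one. In applications $\Gamma(J)\to\infty$ as $J\to0$.

By an \emph{equilibrium} in $\Omega$ we mean an orientation-preserving bi-Lipschitz homeomorphism $u$ of $\R^3$ such that
\begin{equation}\label{weak}
\int_\Omega DW(Du):D\psi\,dx=0\qquad\text{for all }\psi\in C_c^\infty(\Omega;\R^3).
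\end{equation}
So there is no interpenetration of matter, no cavitation and no infinite stress. We call $u$ \emph{wild} if it is not $C^1$ on any nonempty open subset of $\Omega$.

Minimizers of strongly quasiconvex integrals with controlled growth are smooth off a closed null set, by a theorem of Evans \cite{Evans}. For weak solutions this fails. Following Scheffer \cite{Scheffer}, M\"uller and \v Sver\'ak \cite{MS} used convex integration to construct Lipschitz, nowhere $C^1$ solutions for a strongly quasiconvex integrand. Kristensen and Taheri \cite{KT} showed that such solutions can be weak local minimizers, and Sz\'ekelyhidi \cite{Sz} obtained a strongly polyconvex example. Recent work includes a general criterion for such solutions \cite{LY}, irregular polyconvex gradient flows \cite{GKY}, and a singular minimizer from $\R^2$ to $\R^6$ \cite{GT2}. These constructions do not impose the symmetries of elasticity.

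For integrands with rotational symmetry, several recent results point the other way. In the plane, Lipschitz weak solutions of the minimal surface system are smooth \cite{HMT}. There are also rigidity and regularity theorems for functions of the determinant \cite{Tione} and for stationary points of conformally invariant energies \cite{GT1}. Uniqueness is known to fail for smooth equilibria of polyconvex elasticity \cite{HK}, but this says nothing about regularity. To our knowledge it has remained open whether equilibria of a frame-indifferent, isotropic, polyconvex material must be partially regular. We refer to \cite{Ball02,KMS} and \cite[Section 1.1]{GT1} for background.

The symmetries are a real obstacle to the method of \cite{MS,Sz}. Frame indifference forces $DW(F)F^T$ to be symmetric. This relation is preserved under lamination, so the relevant hull has empty interior in the space of pairs $(F,DW)$. The method also relies on a free choice of the Hessian of the integrand at finitely many points, whereas isotropy determines the shear part of the Hessian from the stress.

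In this paper we answer the question in the negative. Our solutions are abundant, in the following sense.

\begin{definition}\label{flexible}
An energy $W$ is \emph{$\varepsilon$-flexible at $F_0\in\GL$} if there is $r_0>0$ with the following property. Let $u_0\in C^1(\R^3;\R^3)$ satisfy $\sup|Du_0-F_0|<r_0$, let $\Omega$ be nonempty, bounded and open, and let $\delta>0$. Then there is a wild equilibrium $u$ in $\Omega$ with
\[
u=u_0\ \text{ outside }\Omega,\qquad \|u-u_0\|_\infty<\delta,\qquad \|Du-F_0\|_\infty<\varepsilon .
\]
\end{definition}

\begin{theorem}[Stable wild equilibria]\label{main}
Let $W_0\in\mathcal B$, let $F_0\in\GL$ have three distinct singular values, and let $\varepsilon>0$. There is $W\in\mathcal B$ such that:
\begin{enumerate}[(i)]
\item $W-W_0\in C_c^\infty(\GL)$ and $\|W-W_0\|_{C^1}<\varepsilon$. Also, $W(F)=W_0(F)$ unless the ordered singular values of $F$ are within $\varepsilon$ of those of $F_0$.
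\item $W$ is $\varepsilon$-flexible at $F_0$.
\item The wild equilibria in \textup{(ii)} can be chosen to be strict weak local minimizers. That is, there are $c,\delta_1>0$ such that
\[
\int_\Omega W(Du+D\psi)\,dx\ \ge\ \int_\Omega W(Du)\,dx+c\int_\Omega|D\psi|^2\,dx
\]
for every Lipschitz map $\psi$ which vanishes outside $\Omega$ and has $\|D\psi\|_\infty<\delta_1$.
\end{enumerate}
\end{theorem}

By (i), $W$ inherits the growth of $W_0$ at infinity and its blow-up as $\det F\to0$. If $W_0$ is given by \eqref{MR}, then $W-c'|F|^2$ still belongs to $\mathcal B$ for small $c'>0$, so $W$ is strongly polyconvex. Since $F_0$ may be close to the identity, the strains can be as small as we like.

Taking $u_0(x)=F_0x$ and letting $\delta\to0$ gives infinitely many equilibria with the same affine boundary values. This should be compared with the uniqueness theorem of Knops and Stuart \cite{KnopsStuart} for classical solutions on star-shaped domains.

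Our second result shows that wild equilibria do not depend on a fine tuning of the energy.

\begin{theorem}[Wild equilibria are generic]\label{generic}
Let $F_0\in\GL$ have three distinct singular values and let $\varepsilon>0$. Give $\mathcal B$ the topology of $C^1$ convergence on compact subsets of $\GL$. Then the energies which are $\varepsilon$-flexible at $F_0$ contain an open and dense subset of $\mathcal B$.
\end{theorem}

\subsection{Some comments on our proofs}

\subsubsection{Theorem \ref{main}: the energy as an unknown}
We take our strategy from the work of Krupa and Sz\'ekelyhidi \cite{KSz} on contact discontinuities for isentropic Euler. They leave the pressure law undetermined and keep only its values at finitely many states, subject to the inequalities imposed by convexity. They use more waves than the smallest ansatz, which is obstructed, and they recover the pressure law at the end by convex interpolation. In the calculus of variations, interpolation of this kind goes back to \cite{Sz}.

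We do the same with the stored energy. The waves are the arms of a $T_N$ configuration in the sense of \cite{Scheffer,Tartar,MS}. For planar polyconvex integrands four arms are impossible \cite{KMS}, and the five arms of \cite{Sz} do not consist of diagonal matrices. In three dimensions we use six arms, along a closed path on the edges of a cube in the space of stretches. The resulting inequalities have a solution in small integers (Lemma \ref{algebra}). All the matrices involved are diagonal, which is what allows an isotropic interpolation.

We also change between Lagrangian and Eulerian coordinates, as \cite{KSz} do for a different purpose. In the deformed configuration the symmetry of the stress is a linear constraint. It remains to absorb errors which make the principal axes of stress and strain differ. Lemma \ref{align} removes such errors exactly, by three laminations which leave the stress unchanged.

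\subsubsection{Theorem \ref{generic}: stability}
In place of the non-degeneracy condition of \cite{MS}, we choose the length of each arm by a feedback rule. The rule makes a neighbourhood of the cycle return into its own interior after six steps (Lemma \ref{cycle}). This property survives perturbations of the energy that are small only in $C^1$.

\subsubsection{Scope}
We do not decide whether \eqref{MR} itself admits wild equilibria, and we do not treat planar elasticity. Our equilibria satisfy \eqref{system} and, equivalently, Cauchy's equations in the deformed configuration. We do not claim that they satisfy the energy--momentum equations, which is the additional condition studied in \cite{DDKT,GT1}.

\subsection{Plan for the paper}
Section \ref{sec:engine} reduces flexibility to the existence of a suitable open set of states. Theorem \ref{main} is proved in Section \ref{sec:main} and Theorem \ref{generic} in Section \ref{sec:generic}. Appendix \ref{sec:tools} contains two standard tools, and Appendix \ref{sec:values} lists the explicit values.

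\section{The convex integration framework}\label{sec:engine}

We write $y=u(x)$. Our unknowns are the inverse deformation $v=u^{-1}$ and the Cauchy stress $\sigma$, as functions of $y$. A \emph{state} is a pair $Z=(G,\sigma)\in\R^{3\times3}\times\mathcal S^{3\times3}$, where $\mathcal S^{3\times 3}$ denotes the symmetric matrices. For a frame-indifferent $W$, set
\[
K_W=\big\{(G,\sigma):\ \det G>0,\ \ \sigma=(\det G)\,DW(G^{-1})\,G^{-T}\big\}.
\]
We will solve $\dv\sigma=0$ together with $(Dv,\sigma)\in K_W$. The associated wave cone is
\[
\Lambda=\{(a\otimes\eta,\tau):\ a,\eta\in\R^3,\ \eta\ne0,\ \tau\in\mathcal S^{3\times3},\ \tau\eta=0\}.
\]

\begin{definition}[Laminates]
A segment $[Z_1,Z_2]$ is a \emph{$\Lambda$-segment} if $Z_1-Z_2\in\Lambda$. A set is \emph{$\Lambda$-convex} if it contains every $\Lambda$-segment whose endpoints it contains. To \emph{split} $\delta_Z$ is to replace it by $\theta\delta_{Z_1}+(1-\theta)\delta_{Z_2}$, where $Z=\theta Z_1+(1-\theta)Z_2$, $0<\theta<1$ and $Z_1-Z_2\in\Lambda$. A \emph{finite laminate} is a probability measure obtained from a Dirac mass by splitting atoms finitely many times.
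\end{definition}

\begin{definition}[Admissible pairs]\label{admissible}
Let $\mathcal U$ be a bounded, open, $\Lambda$-convex set of states. Let $K=K^0\cup\dots\cup K^5\subset K_W$, where the $K^k$ are compact and have pairwise disjoint projections onto the $G$-component. The pair $(\mathcal U,K)$ is \emph{admissible} if the following holds. For every $Z\in\mathcal U$ and $\delta>0$ there is a finite laminate $\mu$ with barycenter $Z$ and atoms in $\mathcal U$ such that $\int\dist(\cdot,K)\,d\mu<\delta$, and $\mu$ has atoms within $\delta$ of two different sets $K^k$.
\end{definition}

\begin{proposition}[Reduction to admissible pairs]\label{engine}
Let $(\mathcal U,K)$ be admissible and $G_0=F_0^{-1}$. Suppose that $(G_0,\sigma_0)\in\mathcal U$ for some $\sigma_0$, and that $|G-G_0|\le\varepsilon'$ on $\mathcal U$, where
\[
2|F_0|\varepsilon'\le1,\qquad 2|F_0|^2\varepsilon'<\varepsilon .
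\]
Then $W$ is $\varepsilon$-flexible at $F_0$. The equilibria can be chosen so that $(Du)^{-1}$ lies in the $G$-projection of $K$ almost everywhere in $\Omega$.
\end{proposition}

\begin{proof}
We use the Baire category method, in the form given in \cite{Kirchheim,DS}. By a \emph{perturbation} in an open set $O$ we mean a field $(D\varphi,\tau)$ with $\varphi\in C_c^\infty(O;\R^3)$, $\tau\in C_c^\infty(O;\mathcal S^{3\times3})$ and $\dv\tau=0$. Every perturbation has mean zero.

\smallskip\noindent\underline{Step 1.}
Let $Z\in\mathcal U$ and $\delta>0$, and take $\mu$ as in Definition \ref{admissible}. Since $\mathcal U$ is $\Lambda$-convex, all segments used to build $\mu$ lie in $\mathcal U$. Apply Lemma \ref{wave} once for each splitting, each time in the open set on which the previous field equals the atom being split. This gives a perturbation $P_Z$ in $(0,1)^3$ such that
\[
Z+P_Z\in\mathcal U\ \text{ everywhere},\qquad \int_{(0,1)^3}\dist(Z+P_Z,K)\,dy<\delta .
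\]
Moreover, there are two balls on which $Z+P_Z$ is within $\delta$ of two different sets $K^k$.

\smallskip\noindent\underline{Step 2.}
If $r_0$ is small, then $u_0$ is a diffeomorphism of $\R^3$, and $v_0=u_0^{-1}$ satisfies $(Dv_0,\sigma_0)\in\mathcal U$ everywhere. Put $\Omega'=u_0(\Omega)$. Let $X_0$ consist of the fields with values in $\mathcal U$ which differ from $(Dv_0,\sigma_0)$ by a perturbation in $\Omega'$. Let $X$ be its weak closure in $L^2(\Omega')$, a compact metrizable space. Each element of $X$ has the form $(Dv,\sigma)$, where $\dv\sigma=0$ in $\Omega'$ and $v$ is Lipschitz on $\R^3$, with $v=v_0$ outside $\Omega'$ and $|Dv-G_0|\le\varepsilon'$.

Fix $\mathbf Z\in X_0$, $\delta>0$ and a ball $B\subset\Omega'$. Each $y\in\Omega'$ has a neighbourhood on which $|\mathbf Z-\mathbf Z(y)|<\delta$, and on which $\mathbf Z$ plus any value of $P_{\mathbf Z(y)}$ lies in $\mathcal U$. By Vitali's theorem there are finitely many disjoint cubes, each inside such a neighbourhood, which cover $\Omega'$ up to measure $\delta$. We may assume that one of them lies in $B$. Divide each cube into $n^3$ equal cubes, and in each of these add a rescaled copy of the corresponding $P_{\mathbf Z(y)}$.

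We obtain $\mathbf Z_n\in X_0$ with $\mathbf Z_n\rightharpoonup\mathbf Z$ and $\int_{\Omega'}\dist(\mathbf Z_n,K)\le C\delta$. For each $n$ there are two balls in $B$ on which $\mathbf Z_n$ is within $2\delta$ of two different sets $K^k$.

\smallskip\noindent\underline{Step 3.}
The inclusion of $X$ into $L^2(\Omega')$ with its norm topology is a pointwise limit of continuous maps, namely mollifications. Hence its points of continuity are residual in $X$. By Step 2, every element of $X$ is a weak limit of elements of $X_0$ along which $\int\dist(\cdot,K)\to0$. At a point of continuity the convergence is strong, so such a point takes values in $K$ almost everywhere.

Let $2c_*>0$ be the least distance between the $G$-projections of two different sets $K^k$. For a ball $B\subset\Omega'$, consider the elements of $X$ for which the averages of $Dv$ over some two balls in $B$ differ by more than $c_*$. They form an open set, which is dense by Step 2. Now let $B$ range over a countable base. We find that, for a residual set of $(Dv,\sigma)\in X$, we have $(Dv,\sigma)\in K$ almost everywhere, and the essential oscillation of $Dv$ is at least $c_*$ on every nonempty open subset of $\Omega'$. By density and the Arzel\`a--Ascoli theorem, $\|v-v_0\|_\infty$ can be taken arbitrarily small.

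\smallskip\noindent\underline{Step 4.}
We have $|F_0Dv-\Id|\le\frac12$ on $\R^3$. So $v$ is an orientation-preserving bi-Lipschitz homeomorphism of $\R^3$, and $u=v^{-1}$ satisfies $|Du-F_0|\le2|F_0|^2\varepsilon'<\varepsilon$. Also $u=u_0$ outside $\Omega$, $\|u-u_0\|_\infty\le\|Du_0\|_\infty\|v-v_0\|_\infty$, and $u$ is nowhere $C^1$ in $\Omega$.

For $\psi\in C_c^\infty(\Omega;\R^3)$, the map $\psi\circ v$ is Lipschitz with compact support in $\Omega'$. Changing variables and using the definition of $K_W$,
\[
\int_\Omega DW(Du):D\psi\,dx=\int_{\Omega'}\sigma:D(\psi\circ v)\,dy=0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We first state the algebraic lemma on which the construction rests. It concerns a model problem in variables $z=(s,p)\in\R^3\times\R^3$, which will later be rescaled stretches and stresses. For $d\in\{\pm e_1,\pm e_2,\pm e_3\}$, a \emph{$d$-segment} is a segment along which $s$ moves parallel to $d$ and $p\cdot d$ is constant. We write $\mathsf m(s)=(s_2s_3,s_3s_1,s_1s_2)$. The index $k$ is taken modulo $6$.

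\begin{lemma}[The six-wave lemma]\label{algebra}
Let $d_0,\dots,d_5$ be $e_1,e_2,e_3,-e_1,-e_2,-e_3$. There are $a_k,b_k,c_k,q_k\in\R^3$, with $c_0=(1,1,1)$ and $|a_k|=\sqrt{11}$, and affine functions $\hat L_k$ on $\R^6$, such that:
\begin{enumerate}[(i)]
\item $(c_k,q_k)$ is the midpoint of a $d_k$-segment from $(a_k,b_k)$ to $(c_{k+1},q_{k+1})$, and
\[
a_k\cdot d_k=3,\qquad c_k\cdot d_k=1,\qquad c_{k+1}\cdot d_k=-1 .
\]
\item The functions $L_k(s)=\hat L_k(s,\mathsf m(s))$ satisfy
\[
L_k(a_k)=0,\qquad \nabla L_k(a_k)=b_k,\qquad L_k(a_j)\le-2\quad\text{for }j\ne k .
\]
\end{enumerate}
\end{lemma}

The proof is in Section \ref{sec:algebra}. We now begin the proof of Theorem \ref{main}.

\medskip\noindent\underline{Step 1: convex interpolation.}
For $N\ge2$ let
\[
\phi_N(s)=\frac{\sqrt{1+100N^2|s|^2}-1}{100N}.
\]
This function is smooth, convex and Lipschitz, with $0\le\phi_N(s)\le|s|/10$ and $D^2\phi_N(0)=N\,\Id$. Using the smooth maximum of Lemma \ref{smax}, define
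\[
\gamma(s,m)=\mathcal M_1\Big(\big(\hat L_k(s,m)+\phi_N(s-a_k)\big)_{k=0}^5\Big),\qquad f(s)=\gamma(s,\mathsf m(s)).
\]
Then $\gamma$ is smooth, convex and globally Lipschitz on $\R^6$. Since $|a_j-a_k|<7$, Lemma \ref{algebra}(ii) shows that at $(a_k,\mathsf m(a_k))$ the $k$th argument of $\mathcal M_1$ exceeds the others by more than $1$. Hence $f=L_k+\phi_N(\cdot-a_k)$ near $a_k$, and
\begin{equation}\label{jets}
\nabla f(a_k)=b_k,\qquad D^2f(a_k)=N\,\Id+D^2L_k .
\end{equation}
The constant matrices $D^2L_k$ do not depend on $N$.

\medskip\noindent\underline{Step 2: an open set of states for the model problem.}

\begin{lemma}\label{cycle}
If $N$ is large enough, there are $\rho,\delta_0\in(0,\frac1{10})$ and $M>0$ such that $D^2f\ge2\,\Id$ on the balls $B_{2\rho}(a_k)$ and the following holds.

Let $\tilde f\in C^1(\overline B_5)$ be strictly convex in each variable separately on these balls, with $\|\tilde f-f\|_{C^1(\overline B_5)}<\delta_0$. Then there are open sets $\mathcal V_k\subset B_5\times B_M$, with $(c_0,q_0)\in\mathcal V_0$, and maps $A_k,T_k\colon\mathcal V_k\to\R^6$ such that for every $z\in\mathcal V_k$:
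\begin{enumerate}[(i)]
\item $A_k(z)=(\hat s,\nabla\tilde f(\hat s))$ with $|\hat s-a_k|\le\rho$, and $T_k(z)\in\mathcal V_{k+1}$;
\item the open segment from $A_k(z)$ to $T_k(z)$ is a $d_k$-segment, contains $z$, and lies in $\mathcal V_k$;
\item if $z\in T_{k-1}(\mathcal V_{k-1})$, then $z=\theta A_k(z)+(1-\theta)T_k(z)$ with $\theta\ge\frac13$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_k=(c_k,q_k)$ and $\pi_k(s,p)=(s-(s\cdot d_k)d_k,\ p\cdot d_k)$. The $d_k$-segments are exactly the segments on which $\pi_k$ is constant. For large $N$, \eqref{jets} lets us choose $\rho$ so that $D^2f\ge2\,\Id$ on each $B_{2\rho}(a_k)$.

Suppose that $|\pi_k(z)-\pi_k(z_k)|<\rho_1$. If $\rho_1<\rho/2$ and $\delta_0$ are small enough, there is exactly one $\hat s$ with
\[
\hat s\in s+\R d_k,\qquad |(\hat s-a_k)\cdot d_k|<\rho/2,\qquad \nabla\tilde f(\hat s)\cdot d_k=p\cdot d_k .
\]
This follows from the intermediate value theorem and the strict convexity of $\tilde f$ in the direction $d_k$. Put $A_k(z)=(\hat s,\nabla\tilde f(\hat s))$. It depends only on $\pi_k(z)$, and it does so continuously. As $\delta_0\to0$ it converges uniformly to the corresponding map for $f$.

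Our feedback rule is
\[
\omega_k(z)=-1+\frac{4}{3N}\,(p-q_k)\cdot d_k .
\]
Let $\mathcal D_k$ be the open set on which $|\pi_k(z)-\pi_k(z_k)|<\rho_1$ and $\omega_k(z)<s\cdot d_k<\hat s\cdot d_k$. For $z\in\mathcal D_k$, let $T_k(z)$ be the point with $s\cdot d_k=\omega_k(z)$ on the line through $A_k(z)$ and $z$. The open segment from $A_k(z)$ to $T_k(z)$ lies in $\mathcal D_k$, and both $A_k$ and $T_k$ are constant on it.

Consider first $\tilde f=f$. Then $T_k$ is smooth near $z_k$, and $T_k(z_k)=z_{k+1}$ by Lemma \ref{algebra}(i). We compute $DT_k(z_k)$ in the variables $\xi=\delta s$ and $\zeta=\delta p/N$. Let $d_k=\pm e_i$. By \eqref{jets}, up to errors $O((|\xi|+|\zeta|)/N)$,
\[
\delta\hat s_i=\zeta_i,\qquad \delta\hat s_j=\xi_j\quad(j\ne i),\qquad \delta(\nabla f(\hat s))/N=\delta\hat s .
\]
Write $T_k(z)=A_k(z)+t(z)\,(z-A_k(z))$. Then $t(z_k)=2$ and $\delta t=O(|\xi|+|\zeta|)$, uniformly in $N$. The variation of $t$ contributes $\delta t\,(q_k-b_k)/N$ to the new value of $\zeta$, which is again an error of the same size. So, as $N\to\infty$, $DT_k(z_k)$ converges to the linear map which acts on the pair $(\xi_i,\zeta_i)$ by $E$ and on each of the other two pairs $(\xi_j,\zeta_j)$ by $P$, where
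\[
E=\begin{pmatrix}0&4/3\\0&1\end{pmatrix},\qquad P=\begin{pmatrix}1&0\\-1&2\end{pmatrix}.
\]
We have
\[
P^2E=\begin{pmatrix}1&0\\-3&4\end{pmatrix}E=\begin{pmatrix}0&4/3\\0&0\end{pmatrix},\qquad\text{hence}\qquad EP^2E=0 .
\]
In the course of the six steps, each pair is acted on by four consecutive factors $E,P,P,E$. Therefore the differential of $T=T_5\circ\dots\circ T_0$ at $z_0$ tends to zero as $N\to\infty$, in the norm $|\xi|+|\zeta|$.

Fix $N$ so that this differential has norm at most $\frac14$, and then fix $\rho$ and $\rho_1$. Let $\mathcal O$ be a small open ball about $z_0$ in the same norm. Then $T$ is defined on $\overline{\mathcal O}$ and maps it into the concentric ball of half the radius. For small $\delta_0$, uniform convergence shows that the map $T$ belonging to $\tilde f$ is defined on $\mathcal O$ and maps $\mathcal O$ into itself. Define
\[
\mathcal V_5=\{z\in\mathcal D_5:T_5(z)\in\mathcal O\},\qquad \mathcal V_k=\{z\in\mathcal D_k:T_k(z)\in\mathcal V_{k+1}\}\quad(k=4,\dots,0).
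\]
These sets are open and $\mathcal O\subset\mathcal V_0$, so (i) and (ii) hold. They lie in $\{|s|<5\}$. By (ii) and downward induction on $k$, their $p$-components are bounded independently of $\tilde f$.

Finally, let $z\in T_{k-1}(\mathcal V_{k-1})$. The coordinate $s\cdot d_k$ is constant on $d_{k-1}$-segments, so it is within $\rho_1$ of $c_k\cdot d_k=1$. At the endpoints $A_k(z)$ and $T_k(z)$ this coordinate is within $\frac1{10}$ of $3$ and of $-1$, respectively. This gives (iii).
\end{proof}

From now on $N,\rho,\delta_0,M$ are fixed.

\medskip\noindent\underline{Step 3: the stored energy.}
After rotating the reference and deformed configurations, we may assume that $F_0=\diag\lambda^0$ with $\lambda^0_1>\lambda^0_2>\lambda^0_3>0$. Let $W_0=g_0\circ\nu$ and $\nu^0=\nu(\lambda^0)$. Let $\ell_0$ be the tangent plane to $g_0$ at $\nu^0$, and put $\alpha=\nabla g_0(\nu^0)$. Apply the strict monotonicity of $\nabla g_0$ to $\nu^0$ and its images under the transpositions in (B1). Together with (B2), this gives
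\begin{equation}\label{order}
\alpha_1>\alpha_2>\alpha_3>0,\qquad 0<\alpha_4<\alpha_5<\alpha_6 .
\end{equation}

We will choose small parameters $\beta,r,\kappa,h\in(0,1)$, in this order. Stretches and model variables are related by
\begin{equation}\label{scale}
\lambda=\lambda^0+h(s-c_0).
\end{equation}
Each of the functions $hs_i$ and $h^2s_is_j$, $i\neq j$, is an affine function of $\nu(\lambda)$, with coefficients bounded uniformly in $h$. So there is an affine map $\mathsf A_h\colon\R^7\to\R^6$, with linear part of norm at most $Ch^{-2}$, such that $\mathsf A_h\nu(\lambda)=(s,\mathsf m(s))$. Put
\[
\Pi(\nu)=h^2\gamma(\mathsf A_h\nu)+\beta|\nu-\nu^0|^2 .
\]
Then $D^2\Pi$ is positive definite, and $\Pi$ is bounded in $C^1(B_1(\nu^0))$ uniformly in $h$ and $\beta$. Moreover $\Pi(\nu(\lambda))=h^2f_*(s)$, where
\[
f_*(s)=f(s)+\beta h^{-2}|\nu(\lambda)-\nu^0|^2 .
\]
The last term has $C^2(\overline B_5)$ norm at most $C\beta$, uniformly in $h$. Fix $\beta$ so that
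\begin{equation}\label{fstar}
\|f_*-f\|_{C^1(\overline B_5)}<\delta_0/2,\qquad D^2f_*\ge\Id\ \text{ on each }B_{2\rho}(a_k).
\end{equation}

There is $c_g>0$ such that $g_0-\ell_0\ge3c_g|\nu-\nu^0|^2$ on $B_r(\nu^0)$ for all small $r$. We also take $r$ so small that the images of $\overline B_r(\nu^0)$ under the $36$ permutations in (B1) are disjoint and lie in $(0,\infty)^7$. Put $\vartheta=c_gr^2/4$. Choose $\kappa$, independently of $h$, so that $\kappa|\Pi|\le\vartheta$ and $\kappa|\nabla\Pi|\le r$ on $B_r(\nu^0)$. On this ball define
\[
g_1=\ell_0+c_gr^2+\kappa\Pi,\qquad g=\mathcal M_\vartheta(g_0,g_1).
\]
Where $|\nu-\nu^0|\ge r/\sqrt2$ we have $g_0-g_1\ge\vartheta$, so $g=g_0$. Where $g_0-\ell_0\le2\vartheta$ we have $g_1-g_0\ge\vartheta$, so $g=g_1$. The second region is a neighbourhood of $\nu^0$ which does not depend on $h$.

Extend $g$ to the permuted balls by symmetry, and by $g_0$ elsewhere. By Lemma \ref{smax}, $D^2g$ is positive definite and $\|g-g_0\|_{C^1}\le Cr$. For small $r$ the first six partial derivatives of $g$ therefore remain positive. Thus $W=g\circ\nu$ belongs to $\mathcal B$.

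The difference $W-W_0$ is supported where the ordered singular values are within $r$ of $\lambda^0$. There they are simple, and hence smooth functions of $F$. So (i) holds if $r$ is small.

For small $h$ we have
\begin{equation}\label{diag}
W(\diag\lambda)=\ell(\lambda)+\kappa h^2f_*(s)\qquad\text{for }|s|\le5,
\end{equation}
where $\ell(\lambda)=\ell_0(\nu(\lambda))+c_gr^2$ is affine in each $\lambda_i$ separately.

\medskip\noindent\underline{Step 4: an admissible pair.}
With a view to Theorem \ref{generic}, we carry out this step for any $\tilde W\in\mathcal B$ for which the function
\begin{equation}\label{tilde}
\tilde f(s)=\frac{\tilde W(\diag\lambda)-\ell(\lambda)}{\kappa h^2}\qquad\text{satisfies}\qquad\|\tilde f-f\|_{C^1(\overline B_5)}<\delta_0 .
\end{equation}
By \eqref{fstar} and \eqref{diag}, $W$ is such an energy. The smallness conditions on $h$ below do not depend on $\tilde W$.

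Since $\nu(\lambda)$ and $\ell(\lambda)$ are affine in each $\lambda_i$, (B2) shows that $\tilde f$ is strictly convex in each variable. So Lemma \ref{cycle} applies. Let $\mathcal V=\bigcup_k\mathcal V_k$.

For $z=(s,p)$, define $\lambda$ by \eqref{scale}. For $Q,R\in SO(3)$ put
\[
t_i=\frac{\lambda_i\,(\partial_i\ell(\lambda)+\kappa hp_i)}{\lambda_1\lambda_2\lambda_3},\qquad
\Psi(z,Q,R)=\big(R\diag(1/\lambda_i)\,Q^T,\ Q\diag(t_i)\,Q^T\big).
\]
The map $z\mapsto(\lambda,t)$ is a diffeomorphism onto an open set. We record three properties of $\Psi$.

\begin{enumerate}[(a)]
\item If $p=\nabla\tilde f(s)$, then $\Psi(z,Q,R)\in K_{\tilde W}$. Indeed, by isotropy $D\tilde W(\diag\lambda)$ is diagonal, with entries $\partial_i\ell+\kappa h\,\partial_i\tilde f$. The claim follows from the invariance of $\tilde W$ under rotations on both sides.

\item $\Psi(\cdot,Q,R)$ maps a $(\pm e_i)$-segment onto a $\Lambda$-segment with $\eta=Qe_i$. Along such a segment $\partial_i\ell$, $p_i$ and the $\lambda_j$ with $j\neq i$ are constant, so $t_i$ is constant. For $j\ne i$, the quantity $\partial_j\ell+\kappa hp_j$ is affine in $\lambda_i$, so $t_j$ is affine in $1/\lambda_i$. Passing from the parameter $\lambda_i$ to $1/\lambda_i$ changes barycentric weights by factors $1+O(h)$.

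\item If $h$ is small, then $t_1>t_2>t_3$ on $B_5\times B_M$. For $i<j$, the limit of $\lambda_1\lambda_2\lambda_3(t_i-t_j)$ as $h\to0$ is
\[
(\alpha_i\nu^0_i-\alpha_j\nu^0_j)+(\alpha_{3+j}\nu^0_{3+j}-\alpha_{3+i}\nu^0_{3+i}),
\]
which is positive by \eqref{order}.
\end{enumerate}

Let $\mathcal R=\{Q\in SO(3):|Q-\Id|<h\}$, and define
\[
\mathcal A=\Psi(\mathcal V\times\mathcal R\times\mathcal R),\qquad
K^k=\Psi\big(\{(s,\nabla\tilde f(s)):|s-a_k|\le\rho\}\times\overline{\mathcal R}\times\overline{\mathcal R}\big).
\]
The sets $K^k$ are compact subsets of $K_{\tilde W}$. Their $G$-projections are disjoint, because the singular values of $G$ determine $s$.

Let $\mathcal U$ be the set of barycenters of finite laminates with atoms in $\mathcal A$. It is the smallest $\Lambda$-convex set containing $\mathcal A$. It is bounded, and $|G-G_0|\le Ch$ on $\mathcal U$. It contains $\Psi(z_0,\Id,\Id)$, whose $G$-component is $G_0$.

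The set $\mathcal A$ is not open, since $\sigma$ commutes with $G^TG$ on $\mathcal A$. Nevertheless:

\begin{lemma}[Alignment of principal axes]\label{align}
The set $\mathcal U$ is open.
\end{lemma}

\begin{proof}
Translates of $\Lambda$-segments are $\Lambda$-segments, so the interior of a $\Lambda$-convex set is $\Lambda$-convex. It is therefore enough to show that every $Z_*=\Psi(z_*,Q_*,R_*)\in\mathcal A$ is an interior point of $\mathcal U$.

Let $(G,\sigma)$ be close to $Z_*=(G_*,\sigma_*)$. By (c), $\sigma=Q\diag(t)\,Q^T$ with $Q$ close to $Q_*$ and $t$ close to its value at $z_*$. Put $f_i=Qe_i$. In the basis $(f_i)$, the off-diagonal entries of $\mathsf C=G^TG$ are small.

Suppose that $\mathsf C_{ij}\ne0$ for some $i\ne j$, and let $\iota$ be its sign. Set
\[
\eta=f_i-\iota f_j,\qquad a=G^{-T}(f_i+\iota f_j),\qquad G_\mu=G+\mu\,a\otimes\eta\quad(\mu\in\R).
\]
Then
\[
G_\mu^TG_\mu=\mathsf C+2\mu\,(f_i\otimes f_i-f_j\otimes f_j)+\mu^2|a|^2\,\eta\otimes\eta .
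\]
The $(i,j)$ entry is $\mathsf C_{ij}-\iota\mu^2|a|^2$. It vanishes at both points $\mu=\pm|\mathsf C_{ij}|^{1/2}/|a|$. The other off-diagonal pairs do not depend on $\mu$. Since $(a\otimes\eta,0)\in\Lambda$, we can split $(G,\sigma)$ into these two nearby states.

Doing this for each of the three pairs $\{i,j\}$, we obtain a finite laminate with at most eight atoms $(G',\sigma)$. Each $G'$ is close to $G_*$, and $G'Q$ has orthogonal columns. Hence $G'=R\diag(1/\lambda_i)\,Q^T$, with $R$ and $\lambda$ close to their values at $Z_*$. As $\mathcal V$ and $\mathcal R$ are open, all the atoms lie in $\mathcal A$ once $(G,\sigma)$ is close enough to $Z_*$.
\end{proof}

We now check that $(\mathcal U,K)$ is admissible, where $K=\bigcup_kK^k$. Any $Z\in\mathcal U$ can first be split into atoms in $\mathcal A$. Consider such an atom $\Psi(z,Q,R)$, with $z\in\mathcal V_k$. By Lemma \ref{cycle}(ii) and (b), it splits into $\Psi(T_k(z),Q,R)$ and $\Psi(z',Q,R)$, where $z'\in\mathcal V_k$ is as close to $A_k(z)$ as we wish. The second atom is then as close to $K^k$ as we wish.

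Repeat this with $T_k(z)\in\mathcal V_{k+1}$, and so on. From the second splitting onwards, Lemma \ref{cycle}(iii) and (b) show that at least a quarter of the remaining mass is placed near $K$ each time, provided $h$ is small. After finitely many splittings we have the laminate required in Definition \ref{admissible}, with atoms near both $K^k$ and $K^{k+1}$.

For small $h$, Proposition \ref{engine} now shows that $\tilde W$ is $\varepsilon$-flexible at $F_0$. In particular, this proves (ii).

\medskip\noindent\underline{Step 5: local minimality.}
Take $\tilde W=W$. Near $F_0$ the ordered singular values $\lambda(F)$ are smooth functions of $F$. Write $s(F)$ for the corresponding point in \eqref{scale}. Almost everywhere in $\Omega$, our equilibria satisfy $|Du-F_0|\le C_0h$ and $s(Du)\in\bigcup_k\overline B_\rho(a_k)$. Thus $Du$ takes values in a fixed compact subset of the open set
\[
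\mathcal N=\Big\{F:\ |F-F_0|<2C_0h,\ \ s(F)\in\bigcup_kB_{2\rho}(a_k)\Big\}.
\]
On $\mathcal N$ we have $W(F)=\mathsf L(F)+\kappa h^2f_*(s(F))$, where $\mathsf L(F)=\ell(\lambda(F))$.

Recall the formula for the Hessian of a function of the singular values \cite{Ball84}. At $F_0$, the Hessian of $F\mapsto\sum_{i=1}^3\alpha_i\lambda_i(F)$ in the direction $H$ equals
\begin{equation}\label{hess}
\frac12\sum_{i<j}\left[\frac{\alpha_i-\alpha_j}{\lambda^0_i-\lambda^0_j}\,(H_{ij}+H_{ji})^2+\frac{\alpha_i+\alpha_j}{\lambda^0_i+\lambda^0_j}\,(H_{ij}-H_{ji})^2\right].
\end{equation}
By \eqref{order}, this is at least $c_1\sum_{i\ne j}H_{ij}^2$ for some $c_1>0$.

Up to a constant, the remaining part of $\mathsf L$ is $\Phi(\cof F)+\alpha_7\det F$. Here $\Phi$ is the combination, with coefficients $\alpha_4,\alpha_5,\alpha_6$, of the singular values taken in increasing order. The same formula and \eqref{order} give $D^2\Phi(\cof F_0)\ge0$. The quadratic terms in $H$ of $\cof(F_0+H)$ and $\det(F_0+H)$ are $\cof H$ and $F_0:\cof H$. So there is a constant matrix $B$ with
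\[
D^2\mathsf L(F_0)[H,H]\ge c_1\sum_{i\ne j}H_{ij}^2+B:\cof H .
\]

Next, $D\lambda(F_0)H=(H_{11},H_{22},H_{33})$. Together with \eqref{fstar}, this gives for $F\in\mathcal N$
\[
D^2W(F)[H,H]\ge c_1\sum_{i\ne j}H_{ij}^2+\kappa\sum_iH_{ii}^2-Ch|H|^2+B:\cof H ,
\]
where $c_1$, $\kappa$ and $C$ are independent of $h$. Fix $h$ so small that the right-hand side is at least $2c|H|^2+B:\cof H$, with $c>0$.

Choose $\delta_1$ so that $Du+H\in\mathcal N$ almost everywhere whenever $|H|<\delta_1$. For $\psi$ as in (iii), Taylor's formula gives
\[
W(Du+D\psi)\ge W(Du)+DW(Du):D\psi+c|D\psi|^2+\tfrac12B:\cof D\psi .
\]
Integrate over $\Omega$. The linear term vanishes by \eqref{weak} and density, and $\int\cof D\psi\,dx=0$ because $\psi$ has compact support in $\R^3$. This proves (iii), and completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Lemma \ref{algebra}}\label{sec:algebra}
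Let $S(s_1,s_2,s_3)=(-s_3,s_1,s_2)$. This is an orthogonal map of order six, and $d_k=S^ke_1$. Put
\[
a_k=S^k(3,1,1),\qquad b_k=S^k(1,-1,-2),\qquad c_k=S^k(1,1,1),\qquad q_k=S^k(1,0,-1).
\]
Then $c_1=(-1,1,1)$ and $q_1=(1,1,0)$, which gives (i) for $k=0$. With $w=s-a_0$, set
\[
L_0(s)=w_1-w_2-2w_3-\tfrac12w_1w_2-w_1w_3,\qquad L_k=L_0\circ S^{-k}.
\]
Since $S$ is a signed permutation, each $L_k$ is an affine function of $(s,\mathsf m(s))$. Clearly $L_0(a_0)=0$ and $\nabla L_0(a_0)=b_0$. The values of $L_0$ at $a_1,\dots,a_5$ are $-2,-2,-18,-2,-2$; see Appendix \ref{sec:values}. This is (ii) for $k=0$. The other indices follow by applying $S^k$. \qed

\section{Proof of Theorem \ref{generic}}\label{sec:generic}

\noindent\underline{Step 1.}
Let $W_0\in\mathcal B$ and $\varepsilon_1\in(0,\varepsilon)$. Let $W$ be the energy constructed in Section \ref{sec:main} with $\varepsilon_1$ in place of $\varepsilon$. We show that every $\tilde W\in\mathcal B$ near $W$ is $\varepsilon$-flexible at $F_0$.

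As before, we may assume that $F_0$ is diagonal. Let $\mathcal K\subset\GL$ be the compact set of matrices $\diag\lambda$, with $\lambda$ given by \eqref{scale} and $|s|\le5$. The function $\tilde f$ in \eqref{tilde} satisfies
\[
\|\tilde f-f_*\|_{C^1(\overline B_5)}\le C\kappa^{-1}h^{-2}\,\|\tilde W-W\|_{C^1(\mathcal K)} .
\]
By \eqref{fstar}, condition \eqref{tilde} therefore holds on a neighbourhood of $W$ in $\mathcal B$. Step 4 of Section \ref{sec:main} used nothing about $\tilde W$ beyond \eqref{tilde} and membership in $\mathcal B$. So every $\tilde W$ in this neighbourhood is $\varepsilon_1$-flexible at $F_0$, and hence $\varepsilon$-flexible.

\smallskip\noindent\underline{Step 2.}
By Step 1, $W$ is an interior point of the set of energies which are $\varepsilon$-flexible at $F_0$. Moreover $\|W-W_0\|_{C^1}<\varepsilon_1$. Since $W_0$ and $\varepsilon_1$ were arbitrary, the interior of this set is dense in $\mathcal B$. \qed

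\appendix

\section{Smooth maxima and localized plane waves}\label{sec:tools}

The first lemma is the regularized maximum of \cite[Chapter I, \S5]{Demailly}.

\begin{lemma}\label{smax}
For each $\vartheta>0$ there is a smooth convex function $\mathcal M_\vartheta\colon\R^n\to\R$ such that
\[
\partial_i\mathcal M_\vartheta\ge0,\qquad \sum_i\partial_i\mathcal M_\vartheta=1,\qquad \max_it_i\le\mathcal M_\vartheta(t)\le\max_it_i+\vartheta,
\]
and $\mathcal M_\vartheta(t)=t_i$ whenever $t_i\ge t_j+\vartheta$ for all $j\ne i$.

If $g=\mathcal M_\vartheta(g_1,\dots,g_n)$ with smooth $g_i$, then at each point there are weights $w_i\ge0$ with sum $1$ such that $\nabla g=\sum w_i\nabla g_i$ and $D^2g\ge\sum w_iD^2g_i$.
\end{lemma}

\begin{proof}
Convolve $t\mapsto\max_it_i$ with a smooth, even probability density supported in the cube $[-\vartheta/2,\vartheta/2]^n$. The last statement follows from the chain rule, with $w_i=\partial_i\mathcal M_\vartheta$.
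\end{proof}

\begin{lemma}\label{wave}
Let $Z=\theta Z_1+(1-\theta)Z_2$ with $0<\theta<1$ and $Z_1-Z_2\in\Lambda$. Let $O\subset\R^3$ be bounded and open, and let $\delta>0$. There is a perturbation $(D\varphi,\tau)$ in $O$ such that $Z+(D\varphi,\tau)$ stays within $\delta$ of $[Z_1,Z_2]$ and equals $Z_i$ on an open set $O_i\subset O$, where
\[
|O_1|\ge(1-\delta)\theta|O|,\qquad |O_2|\ge(1-\delta)(1-\theta)|O| .
\]
\end{lemma}

\begin{proof}
In a suitable orthonormal basis, $Z_1-Z_2=(a\otimes e_3,\diag(\tau_1,\tau_2,0))$. For a scalar function $\phi$, put $\varphi=a\,\partial_3\phi$ and
\[
\tau=\sum_{j=1}^2\tau_j\Big(\partial_{33}\phi\;e_j\otimes e_j-\partial_{j3}\phi\,(e_j\otimes e_3+e_3\otimes e_j)+\partial_{jj}\phi\;e_3\otimes e_3\Big).
\]
Then $\tau$ is symmetric and divergence-free.

Take $\phi=n^{-2}\chi(y)\,\zeta(ny_3)$. Here $\chi\in C_c^\infty(O;[0,1])$ equals $1$ on an open set of almost full measure. The function $\zeta$ is smooth and $1$-periodic, with $-\theta\le\zeta''\le1-\theta$. We choose it so that $\zeta''=1-\theta$ on an interval of length almost $\theta$, and $\zeta''=-\theta$ on an interval of length almost $1-\theta$. Then
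\[
(D\varphi,\tau)=\chi\,\zeta''(ny_3)\,(Z_1-Z_2)+O(1/n),
\]
and the error vanishes on the open set where $\chi=1$. Take $n$ large.
\end{proof}

\section{Explicit values for Lemma \ref{algebra}}\label{sec:values}

In the last column, $L_0=w_1-w_2-2w_3-\frac12w_1w_2-w_1w_3$ is evaluated at $w=a_k-a_0$.
\[
\begin{array}{c|cccc|cr}
k&c_k&q_k&a_k&b_k&a_k-a_0&L_0(a_k)\\\hline
0&(1,1,1)&(1,0,-1)&(3,1,1)&(1,-1,-2)&(0,0,0)&0\\
1&(-1,1,1)&(1,1,0)&(-1,3,1)&(2,1,-1)&(-4,2,0)&-2\\
2&(-1,-1,1)&(0,1,1)&(-1,-1,3)&(1,2,1)&(-4,-2,2)&-2\\
3&(-1,-1,-1)&(-1,0,1)&(-3,-1,-1)&(-1,1,2)&(-6,-2,-2)&-18\\
4&(1,-1,-1)&(-1,-1,0)&(1,-3,-1)&(-2,-1,1)&(-2,-4,-2)&-2\\
5&(1,1,-1)&(0,-1,-1)&(1,1,-3)&(-1,-2,-1)&(-2,0,-4)&-2
\end{array}
\]

\end{document}
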